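\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\SN}{\mathbb{S}^N}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}

\title[Convexity and dimension reduction on $\SN$]{Convexity and sharp dimension reduction for a $Q$-curvature-type problem on $\SN$ in an asymptotically optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-constant solution of
$$\alpha P_Nu+(N-1)!\left(1-\frac{e^{Nu}}{\int_{\SN}e^{Nu}dw}\right)=0\qquad\text{on }\SN,\quad\alpha\neq1,$$
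is a convex function of fewer than $\frac1\alpha-1$ linear coordinates. This holds for all $N\ge3$ when $\alpha\ge\frac2{N+1}$, and for all large $N$ when $\alpha\ge\frac{1+\eps}N$. The number of coordinates is sharp. The range of $\alpha$ is asymptotically optimal, since the bound is vacuous below $\frac1{N+2}$. The argument combines moving spheres with a count of the zero modes produced by rotations.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $dw$ be the rotation-invariant probability measure on $\SN$. Given $\alpha>0$, this paper concerns the $Q$-curvature-type equation
\begin{equation}\label{eq:main}
\alpha P_Nu+(N-1)!\left(1-\frac{e^{Nu}}{\int_{\SN}e^{Nu}\,dw}\right)=0\qquad\text{on }\SN .
\end{equation}
The conformally covariant operator $P_N$ annihilates constants and multiplies spherical harmonics of degree $l\ge1$ by $\Gamma(l+N)/\Gamma(l)$. It is a differential operator for even $N$ and is nonlocal for odd $N$.

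The solutions of \eqref{eq:main} are the critical points of
$$J_{\alpha,N}(u)=\frac\alpha2\int uP_Nu\,dw+(N-1)!\int u\,dw-\frac{(N-1)!}N\log\int e^{Nu}dw .$$
Beckner \cite{Be} proved that $J_{1,N}\ge0$. If $e^{Nu}dw$ has its center of mass at the origin, the functional stays bounded below for $\alpha>\frac12$ \cite{CY,WX}.

On $\mathbb S^2$, all solutions are constant for $\frac12\le\alpha<1$, by work of Gui--Wei \cite{GW} and Gui--Moradifam \cite{GM}. For $\alpha\ge\frac13$, axial symmetry was obtained under an additional hypothesis in \cite{GM2}, and uniqueness at $\alpha=\frac13$ was recently proved in \cite{CGMZ}. Gui and Hu \cite{GH} constructed solutions without axial symmetry, among them solutions concentrating at an equilateral triangle as $\alpha\to\frac13$.

In dimension $N\ge3$, Gui, Li, Wei and Ye settled the constrained Beckner inequality \cite{GLWY}. Then Gui, Hu, Li, Wei, Xie and Ye \cite{GHLWXY} showed that \eqref{eq:main} has only constant solutions when $\alpha\ge\frac12$, $\alpha\ne1$. This conclusion fails below $\frac12$, where Gui, Hu and Xie \cite{GHX} found non-constant axially symmetric solutions. We show that it is the first of a sequence of rigidity statements, with thresholds $\frac12,\frac13,\frac14,\dots$.

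\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is $N_0(\eps)$ with the following property. Let $\alpha\neq1$, and assume that one of the following holds:
\begin{itemize}
\item[(A)] $N\ge3$ and $\alpha\ge\frac2{N+1}$;
\item[(B)] $N\ge N_0(\eps)$ and $\alpha\ge\frac{1+\eps}N$.
\end{itemize}
Then every non-constant weak solution $u\in H^{N/2}(\SN)$ of \eqref{eq:main} has, after a rotation, the form
$$u(\xi)=U(\xi_1,\dots,\xi_k),\qquad 1\le k<\frac1\alpha-1,$$
where $U$ is smooth and convex on the closed unit ball of $\R^k$.
\end{theorem}

\begin{corollary}\label{cor}
Let $k\ge0$ be an integer, $\alpha\ge\frac1{k+2}$ and $\alpha\ne1$. Suppose that $N\ge2k+3$, or that $N\ge(1+\eps)k$ and $k\ge k_0(\eps)$. Then every solution of \eqref{eq:main} is invariant under a conjugate of $O(N+1-k)$.
\end{corollary}

The case $k=0$ is the main theorem of \cite{GHLWXY}, which thus receives a different proof. For $k=1$ we obtain axial symmetry when $N\ge5$ and $\alpha\ge\frac13$. None of the thresholds can be lowered:

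\begin{theorem}\label{thm:sharp}
Let $N\ge3$ and $1\le k\le N-1$. There are $\alpha_i\to\frac1{k+1}$ and solutions $u_i$ of \eqref{eq:main} with $\alpha=\alpha_i$ which are functions of $k$ linear coordinates, and of no fewer. The normalized measures $e^{Nu_i}dw$ concentrate at the vertices of a regular $k$-simplex.
\end{theorem}

\begin{remark}
For $\alpha<\frac1{N+2}$, every function on $\SN$ depends on fewer than $\frac1\alpha-1$ coordinates. So (B) covers, up to a factor $1+o(1)$, the whole range in which the bound has content. We expect the bound to hold for all $N\ge3$ and $\alpha\ge\frac1{N+1}$, but we have not proved this. In particular, our argument does not reach $\alpha=\frac13$ when $N=3,4$.
\end{remark}

\begin{remark}
Weak solutions are smooth, by the argument of \cite[Proposition 2.2]{GLWY}; see \cite[Remark 1.2]{GHLWXY}.
\end{remark}

From \cite{GLWY,GHLWXY} we borrow the logarithmic representation of $u$, the covariance matrix $M$ of the normalized density, and the idea of applying the Cauchy--Schwarz inequality to the kernel $(1-\xi\cdot\eta)^{-1}$. Those papers estimate the largest eigenvalue of $M$, whereas we work with the smallest. Symmetry is read off from $M$, as in the Maier--Saupe model \cite{FS,LZZ}.

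We first move spheres along a lowest eigenvector of $M$. For the method we refer to \cite{CLO,Li,JLX}. When $\alpha<1$ the usual comparison has the wrong sign, and we compensate for this with the moments of the density. Every eigendirection with a larger eigenvalue then yields a zero mode of the linearized equation. We count these modes by Bessel's inequality and a ground state representation of the kind used in \cite{FLS}. This count works only up to $k\approx N/2$. To go further we prove that $u$ is convex. Convexity forces the density to be spread out in every direction, which supplies the missing term.

Section \ref{sec:2} establishes the symmetry. Section \ref{sec:3} contains the estimates for the linearized equation, and Section \ref{sec:4} the convexity and spreading estimates. The two theorems are proved in Sections \ref{sec:5} and \ref{sec:6}.

\section{Integral identities and the lowest eigenspace of \texorpdfstring{$M$}{M}}\label{sec:2}

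For a solution $u$, put
$$g=\frac{e^{Nu}}{\int e^{Nu}dw},\qquad V=\log g,\qquad d\mu=g\,dw,\qquad M=\int\xi\otimes\xi\,d\mu,\qquad\beta=\frac N\alpha .$$

\begin{lemma}[Lemmas 2.1--2.3 in \cite{GHLWXY}]\label{lem:known}
There is a constant $c_u$ such that
\begin{equation}\label{eq:green}
V(\xi)=c_u-\beta\int\log(1-\xi\cdot\eta)\,d\mu(\eta).
\end{equation}
If $v$ is a unit vector, $x=v\cdot\xi$, $y=v\cdot\eta$ and $\varphi\in C^1([-1,1])$, then
\begin{equation}\label{eq:chord}
\iint\frac{(x-y)(\varphi(x)-\varphi(y))}{1-\xi\cdot\eta}\,d\mu\,d\mu=2(1-\alpha)\int x\varphi\,d\mu+\frac{2\alpha}N\int(1-x^2)\varphi'\,d\mu .
\end{equation}
If $\alpha\ne1$, then $\int\xi\,d\mu=0$.
\end{lemma}

Until the end of Section \ref{sec:5} we assume the hypotheses of Theorem \ref{thm:main}. In case (B) we may suppose that $\alpha\le\frac2N$, since otherwise (A) applies. In that case $N$ is taken large, and $C$ denotes constants depending only on $\eps$.

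Let $m\le\frac1{N+1}$ be the least eigenvalue of $M$ and let $E$ be its eigenspace. Put $d=\dim E$ and $k=N+1-d$. Fix a unit vector $e\in E$, and write $\xi=(x,\xi')$ and $\eta=(y,\eta')$ according to $\R^{N+1}=\R e\oplus e^\perp$. Then
\begin{equation}\label{eq:moments}
\int\eta\,d\mu=0,\qquad\int y\eta'\,d\mu=0,\qquad\int y^2d\mu=m .
\end{equation}

\subsection{Conformal reflections}
For $0<a<1$ let $\Sigma_a=\{x>a\}$ and
$$\lambda(\xi)=\frac{1-2ax+a^2}{1-a^2},\qquad R\xi=\Big(a+\frac{a-x}{\lambda(\xi)},\ \frac{\xi'}{\lambda(\xi)}\Big).$$
The map $R$ is the conformal reflection in $\partial\Sigma_a$. Its Jacobian is $\lambda^{-N}$. Moreover $\lambda\circ R=1/\lambda$, and $\lambda<1$ in $\Sigma_a$. One checks that
\begin{equation}\label{eq:refl}
\lambda(\xi)(1-R\xi\cdot\eta)=1-\xi\cdot\eta+\frac{2(x-a)(y-a)}{1-a^2}.
\end{equation}
Hence the kernel $K(\xi,\eta)=\log\frac{\lambda(\xi)(1-R\xi\cdot\eta)}{1-\xi\cdot\eta}$ is symmetric, and it is odd under $R$ in each variable. For $\xi\in\Sigma_a$ define
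$$H_a(\xi)=N+\frac{V(R\xi)-V(\xi)}{|\log\lambda(\xi)|}.$$
By \eqref{eq:green},
\begin{equation}\label{eq:Ha}
\frac{H_a(\xi)}\beta+1-\alpha=-\frac1{|\log\lambda(\xi)|}\int K(\xi,\eta)\,d\mu(\eta).
\end{equation}

\begin{lemma}\label{lem:gap}
Suppose that $H_a\ge n\ge\frac12$ in $\Sigma_a$. Then
$$\frac{H_a}\beta+1-\alpha\ge\frac{(1-\Delta)^2}{1+m}\quad\text{in }\Sigma_a,$$
where $0\le\Delta\le\frac8{15}m$. If $n\ge1$, then also $\Delta\le\frac m2$ and $\Delta\le\frac m{\sqrt n}+e^{-\sqrt n}$.
\end{lemma}

\begin{proof}
For $\eta\in\Sigma_a$ write $R\eta=\tilde\eta=(\tilde y,\tilde\eta')$, $r=\lambda(\eta)$ and $h=a-\tilde y$. Then
\begin{equation}\label{eq:rel}
y-a=rh,\quad\eta'=r\tilde\eta',\quad1-ay=r(1-a\tilde y),\quad y-r\tilde y=\frac{1-r}a=\frac{2rh}{1-a^2}.
\end{equation}
On $\Sigma_a$ put $d\tilde\mu=g(\tilde\eta)r^{-N}dw(\eta)$ and $\vartheta=r^{H_a(\eta)}\le r^n$. For every function $\phi$,
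\begin{equation}\label{eq:fold}
\int\phi\,d\mu=\int_{\Sigma_a}\big(\phi(\tilde\eta)+\vartheta\phi(\eta)\big)\,d\tilde\mu .
\end{equation}

\emph{Step 1: a lower bound for the kernel.} Fix $\xi\in\Sigma_a$. For $0\le t\le1$ let
$$\lambda_t=1-t+t\lambda(\xi),\qquad p_t=\frac{(1-t)\xi+t\lambda(\xi)R\xi}{\lambda_t},\qquad c=\frac{2(x-a)}{1-a^2}.$$
By \eqref{eq:refl},
$$-K(\xi,\tilde\eta)=\int_0^1\frac{c\,h}{1-p_t\cdot\tilde\eta}\,\frac{dt}{\lambda_t},\qquad\int_0^1\frac{c\,dt}{\lambda_t}=\frac{|\log\lambda(\xi)|}a .$$
Let $p$ be the average of $p_t$ with weight $dt/\lambda_t$, so that $|p|\le1$. Since $p_t\cdot e-a=(1-2t)(x-a)/\lambda_t$ and $\lambda_t$ decreases, we have $p\cdot e\le a$. We use \eqref{eq:Ha} and \eqref{eq:fold}, then Jensen's inequality in $t$, and then the Cauchy--Schwarz inequality. This gives
$$\frac{H_a(\xi)}\beta+1-\alpha\ge\frac1a\int_{\Sigma_a}\frac{h(1-\vartheta)}{1-p\cdot\tilde\eta}\,d\tilde\mu\ge\frac{I_1^2}{aI_2},$$
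where
$$I_1=\int_{\Sigma_a}h\sqrt{(1-\vartheta)(1-\vartheta r^2)}\,d\tilde\mu,\qquad I_2=\int_{\Sigma_a}h(1-\vartheta r^2)(1-p\cdot\tilde\eta)\,d\tilde\mu .$$

\emph{Step 2: $I_2\le a(1+m)$.} Apply \eqref{eq:fold} to $(a-y)\eta'$, $(a-y)(1-ay)$ and $(a-y)y$. By \eqref{eq:moments} and \eqref{eq:rel} we obtain $I_2=a(1+m)+(a-p\cdot e)I_3$, where
$$I_3=\int_{\Sigma_a}h(1-\vartheta r^2)\tilde y\,d\tilde\mu=-m+\frac{1-a^2}2\int_{\Sigma_a}\vartheta(y-r\tilde y)^2d\tilde\mu .$$
Since $\frac\vartheta2(y-r\tilde y)^2\le\tilde y^2+\vartheta y^2$, and the right side has integral $m$, we get $I_3\le0$.

\emph{Step 3: the estimate of $I_1$.} We have $\int_{\Sigma_a}h(1-\vartheta r)\,d\tilde\mu=a$ and $y-\tilde y=(1+r)h$. Hence $I_1=a(1-\Delta)$, with
$$\Delta=\int_{\Sigma_a}\frac{\vartheta(y-\tilde y)(y-r\tilde y)}{(1+r)D}\,d\tilde\mu,\qquad D=\frac{1-\vartheta r+\sqrt{(1-\vartheta)(1-\vartheta r^2)}}{1-r}.$$
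Now
$$\vartheta(y-\tilde y)(y-r\tilde y)\le\vartheta\big(y-\tfrac{1+r}2\tilde y\big)^2\le\big(1+\tfrac{\vartheta(1+r)^2}4\big)(\tilde y^2+\vartheta y^2),$$
and $\frac1{1+r}\le1-\frac r2$. So the integrand of $\Delta$ is at most
$$\frac{4+\vartheta-r}{4D}\,(\tilde y^2+\vartheta y^2).$$
Note that $D$ decreases with $\vartheta$.

Since $\vartheta\le\varrho:=\sqrt r$ and $1+\varrho+\dots+\varrho^4\ge(1+\frac12\varrho+\frac38\varrho^2)^2$, we have $D\ge(2+\frac32\varrho+\frac{11}8\varrho^2)/(1+\varrho)$. Therefore
$$\frac{4+\vartheta-r}{4D}\le\frac{4+5\varrho-\varrho^3}{8+6\varrho+\frac{11}2\varrho^2}\le\frac8{15}.$$
The last inequality is equivalent to $(1-4\varrho)(4-11\varrho)+15\varrho^3\ge0$. Here the product is at least $-\frac{25}{176}$, and it is negative only if $\varrho>\frac14$, in which case $15\varrho^3>\frac{15}{64}$.

If $n\ge1$, then $\vartheta\le r$ and $D\ge2\frac{1-r^n}{1-r}\ge2$. This gives $\Delta\le\frac m2$. Moreover, $D\ge\sqrt n$ where $r\ge1-n^{-1/2}$. Elsewhere the integrand of $\Delta$ is at most $\vartheta\le e^{-\sqrt n}$.
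\end{proof}

\subsection{Moving the spheres}

\begin{proposition}\label{prop:sym}
The function $V$ is invariant under $O(E)$. The function $H=N-\nabla x\cdot\nabla V/x$ satisfies $H\ge\frac12$ in case {\rm(A)}, and $H\ge\eps N/4$ in case {\rm(B)}.
\end{proposition}

\begin{proof}
Use the coordinate $t$ defined by $x=\tanh t$, and let $a=\tanh t_0$. Then $R$ is the map $t\mapsto2t_0-t$. At a point with $t=t_0+\sigma$,
$$H_a=N-\int_{t_0-\sigma}^{t_0+\sigma}\partial_tV\,dt\Big/\int_{t_0-\sigma}^{t_0+\sigma}\tanh t\,dt,$$
where the integrals are taken along its meridian. Since $\partial_tV=O(1/\cosh t)$, this expression is continuous for $t_0>0$ and $\sigma\in[0,\infty]$. It tends to $N$ uniformly as $t_0\to\infty$. Hence $\inf H_a$ is continuous in $a\in(0,1)$ and tends to $N$ as $a\to1$.

In case (A) take $(n,\kappa)=(\frac12,\frac8{15})$ if $N\le16$, and $(n,\kappa)=(1,\frac12)$ if $N\ge17$. In case (B) take $n=\eps N/4$. We claim that $\inf H_a>n$ for all $a$. Otherwise $\inf H_a=n$ for some $a$, and Lemma \ref{lem:gap} gives
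$$1-\alpha\Big(1-\frac nN\Big)\ge\frac{(1-\Delta)^2}{1+m}.$$
In case (B) the left side is at most $1-\frac{1+\eps/2}N$ and the right side is at least $1-\frac{1+o(1)}N$, which is impossible. In case (A) we use $\alpha\ge\frac2{N+1}$, $m\le\frac1{N+1}$ and $\Delta\le\kappa m$ to get
$$(1-2\kappa)N^2+\big((1-\kappa)^2+2-2n\big)N-4n\le0 .$$
For $3\le N\le16$ this reads $-15N^2+274N-450\le0$, and for $N\ge17$ it reads $N\le16$. Both are false, so the claim holds.

Letting $a\to0$ we find $g(-x,\xi')\ge g(x,\xi')$ for $x>0$. Since $\int x\,d\mu=0$, equality holds everywhere. The unit vector $e\in E$ was arbitrary, so $V$ is $O(E)$-invariant. Finally, as $V$ is even in $t$, we have $H_a\to N-\partial_tV/\tanh t=H$ when $a\to0$.
\end{proof}

\section{Estimates for the linearized equation}\label{sec:3}

\subsection{Lifting to \texorpdfstring{$\mathbb S^{N+2}$}{a larger sphere}}
By Whitney's theorem \cite{Wh}, a smooth function on $\SN$ that is even in $x$ is a smooth function of $\xi'$ on the closed unit ball of $e^\perp$. We regard $V$ and $H$ in this way. For $v\perp e$, let $V_v$ and $V_{vv}$ denote the derivatives of $V$ in the direction $v$ in this ball. Let $z$ be the projection of $\xi$ onto $E^\perp$. By Proposition \ref{prop:sym}, $V$, $H$ and $V_v$ depend only on $z$.

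We now replace $x$ by three variables. Points of $\mathbb S^{N+2}$ are written $\xi=(x_1,x_2,x_3,\xi')$, with $x^2=x_1^2+x_2^2+x_3^2$, and similarly for $\eta$. Let $\pi$ be the measure on $\mathbb S^{N+2}$ with density $g(\xi')/(N+1)$ with respect to the uniform probability measure. Then
$$\int\phi(\xi')\,d\pi=\int\phi(\xi')\,x^2d\mu .$$
On $\mathbb S^{N+2}$ we write $s=\xi\cdot\eta$ and $s'=\xi'\cdot\eta'$. A hat indicates that a function is evaluated at $\eta$.

\begin{lemma}\label{lem:id}
We have
\begin{gather}
\int d\pi=m,\qquad\int H\,d\pi=1-m,\qquad\int(H+2)\xi\,d\pi=0,\label{eq:m1}\\
\int(H+3)|z|^2d\pi=1-dm,\qquad\int(H+3)x_1^2\,d\pi=m .\label{eq:m2}
\end{gather}
For every unit vector $v\perp e$,
\begin{gather}
\int V_v\,d\pi=0,\qquad\int(v\cdot\xi)V_v\,d\pi=v^TMv-m,\label{eq:m3}\\
\int\frac{\hat H}{1-s}\,d\pi(\eta)=\frac H\beta+1-\alpha,\qquad\int\frac{\hat V_v}{1-s}\,d\pi(\eta)=\frac{V_v}\beta .\label{eq:lin}
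\end{gather}
\end{lemma}

\begin{proof}
On $\SN$ we have $\operatorname{div}(g\nabla x)=-xHg$. Hence, for Lipschitz $\phi$,
\begin{equation}\label{eq:ibp}
\int x\phi H\,d\mu=\int\nabla\phi\cdot\nabla x\,d\mu .
\end{equation}
Taking $\phi=x\chi(\xi')$, with $\chi$ a homogeneous polynomial of degree $l$, gives $\int(H+l+1)\chi\,d\pi=\int\chi\,d\mu$. This implies \eqref{eq:m1} and \eqref{eq:m2}; for the last identity use $3\int(H+3)x_1^2d\pi=\int(H+3)(1-|\xi'|^2)d\pi$.

The rotation field $X=x\nabla(v\cdot\xi)-(v\cdot\xi)\nabla x$ satisfies $\operatorname{div}(gX)=xV_vg$. Testing this against $x$ and $x(v\cdot\xi)$ gives \eqref{eq:m3}.

If $\nabla x$ acts on both variables of $\log(1-\xi\cdot\eta)$, the result is $-(x+y)$. For $X$ the result is $0$. So differentiating \eqref{eq:green} and integrating by parts yields
$$x(H+\beta-N)=-\beta\int\log(1-\xi\cdot\eta)\,y\hat H\,d\mu,\qquad xV_v=-\beta\int\log(1-\xi\cdot\eta)\,y\hat V_v\,d\mu .$$
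The part of $-\log(1-\xi\cdot\eta)$ that is odd in $y$ equals $\frac{xy}2\int_{-1}^1\frac{dc}{1-s'-cxy}$. This is $xy$ times the average of $\frac1{1-s}$ over the direction of $(y_1,y_2,y_3)$. Hence \eqref{eq:lin} follows.
\end{proof}

For bounded functions on $\mathbb S^{N+2}$ define
$$Q(\psi)=\frac1\beta\int\psi^2d\pi-\iint\frac{\psi\hat\psi}{1-s}\,d\pi\,d\pi,\qquad\E(f)=\frac12\iint\frac{(f-\hat f)^2}{1-s}\,H\hat H\,d\pi\,d\pi .$$
By \eqref{eq:lin},
\begin{equation}\label{eq:gs}
Q(Hf)=\E(f)-(1-\alpha)\int Hf^2d\pi,\qquad Q(V_v)=0 .
\end{equation}
By \eqref{eq:m3}, the space $\mathcal F=\{V_v/H:v\in E^\perp\}$ has dimension $k$, and $\int Hf\,d\pi=0$ for $f\in\mathcal F$.

\subsection{A lower bound for \texorpdfstring{$\E$}{E} in case (A)}
Let $n=\min H\ge\frac12$, $\delta=\frac2{4n+3}$ and $\gamma=1-\delta$. Then $\gamma^2<2n\delta$, so
\begin{equation}\label{eq:gamma}
(H+\gamma)^2<H(H+2),\qquad\int(H+\gamma)\,d\pi=1-\delta m .
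\end{equation}

\begin{proposition}\label{prop:A}
Let $4\le L\le N+1$ and $\alpha\ge\frac2L$. Put $j=\frac L2-1$ and $m_L=m+\frac{1-Lm}j$. Suppose that $f$ is continuous and non-constant, $\int(H+\gamma)f\,d\pi=0$, and $\E(f)\le(1-\frac2L)\int Hf^2d\pi$. Then
$$m_L\int\frac{(H+2)^2}{H+3}f^2d\pi<\Big|\int(H+2)f\xi\,d\pi\Big|^2 .$$
\end{proposition}

\begin{proof}
Put $\theta=Lm\in(0,1]$. We first show that $\nu:=2n+1$ satisfies $\nu\ge\nu_*:=(L-1)(2-\theta)$. This is clear if $n\ge L-1$, so assume $n<L-1$. Evaluate \eqref{eq:lin} at a minimum point of $H$. The Cauchy--Schwarz inequality, \eqref{eq:m1} and \eqref{eq:gamma} give
$$1-\frac2L\Big(1-\frac n{L-1}\Big)\ge\frac n\beta+1-\alpha\ge\frac{\big(\int\sqrt{H(H+2)}\,d\pi\big)^2}{\int(\hat H+2)(1-s)\,d\pi(\eta)}\ge\frac{1-2m/\nu}{1+m}.$$
Equivalently,
$$\Psi(\nu):=\frac{(\nu-1)(1+m)}{L-1}+\frac{2\theta}\nu-(2-\theta+2m)\ge0 .$$
The function $\Psi$ is convex, and
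$$\Psi(2)\le\frac{L+1}{L(L-1)}-\frac2L<0,\qquad(L-1)\Psi(\nu_*)=\frac{2\theta}{2-\theta}-1-\theta^2-m(1-\theta)\le0 .$$
As $\nu\ge2$, it follows that $\nu\ge\nu_*$. Consequently
\begin{equation}\label{eq:c}
c:=L\delta\le\frac L{\nu_*+\frac12}\le\frac8{13-6\theta}\le\min\Big\{\frac87,\ \frac23(1+\theta)\Big\}.
\end{equation}

Let $\Lambda=\frac{1+m}{1-2/L}$. By \eqref{eq:gamma} and the arithmetic--geometric mean inequality,
$$\frac{\Lambda^2H\hat H}{1-s}>2\Lambda(H+\gamma)(\hat H+\gamma)-(H+2)(\hat H+2)(1-s).$$
Integrate this against $\frac12(f-\hat f)^2$, and use \eqref{eq:m1} and the hypotheses on $f$. We obtain $\int Wf^2d\pi<|\int(H+2)f\xi\,d\pi|^2$, where
\begin{align*}
W&=2\Lambda(1-\delta m)(H+\gamma)-(1+m)(H+2)-\Lambda(1+m)H\\
&\ge\frac{1+m}j\Big[\Big(1-\frac\theta2-cm\Big)H+2-c(1+m)\Big].
\end{align*}
Now $jm_L=1-\frac\theta2-m$ and $m\le\frac14$. So \eqref{eq:c} gives
\begin{align*}
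(1+m)\big(1-\tfrac\theta2-cm\big)-jm_L&=m\big(2-c-\tfrac\theta2-cm\big)\ge0,\\
2-c(1+m)-\tfrac43jm_L&=\tfrac23(1+\theta)-c+m\big(\tfrac43-c\big)\ge0 .
\end{align*}
Hence $W\ge m_L(H+\frac43)\ge m_L\frac{(H+2)^2}{H+3}$.
\end{proof}

\subsection{A lower bound for \texorpdfstring{$Q$}{Q} in case (B)}
In case (B) set
$$b=\frac\alpha{1-\alpha}\in\Big[\frac{1+\eps}N,\frac3N\Big],\qquad\tau=\frac{\eps^2}{64},\qquad\D(f)=\frac12\iint\frac{(s+b)^2}{1-s}(f-\hat f)^2H\hat H\,d\pi\,d\pi .$$

\begin{proposition}\label{prop:B}
In case {\rm(B)} there is $C_1=C_1(\eps)$ such that every bounded $f$ with $\int Hf\,d\pi=0$ satisfies
$$(1+b)^2Q(Hf)\ge\int\Big[\big(b-(1+\tau)m\big)H-\frac{C_1}N\Big]f^2d\pi+(1-\tau)\D(f)-\Big|\int(H+2)f\xi\,d\pi\Big|^2 .$$
\end{proposition}

\begin{proof}
With $\ell=s+b$ we have $\frac{(1+b)^2}{1-s}=1+b+\ell+\frac{\ell^2}{1-s}$. Since $H\ge\eps N/4$,
$$\big|\ell H\hat H-\ell(H+2)(\hat H+2)\big|\le4|\ell|(H+\hat H)\le\frac{\tau\ell^2}{1-s}H\hat H+\frac CN(H+\hat H).$$
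Hence
$$\frac{(1+b)^2H\hat H}{1-s}\ge(1+2b)H\hat H+s(H+2)(\hat H+2)+(1-\tau)\frac{\ell^2H\hat H}{1-s}-\frac CN(H+\hat H).$$
Integrating against $\frac12(f-\hat f)^2$ and using \eqref{eq:m1}, we get
$$(1+b)^2\E(f)\ge(1+2b)(1-m)\int Hf^2d\pi-\Big|\int(H+2)f\xi\,d\pi\Big|^2+(1-\tau)\D(f)-\frac CN\int(mH+1)f^2d\pi .$$
The claim follows for large $N$ from \eqref{eq:gs}, because $(1+b)^2(1-\alpha)=1+b$.
\end{proof}

\begin{lemma}\label{lem:mom}
In case {\rm(B)}, for every unit vector $v\perp e$,
$$\int x^2H\,d\pi\le3m,\qquad\int|x|^3d\mu+\int|x|^3H\,d\pi\le\frac{Cm}{\sqrt N},\qquad\int x^2(v\cdot\xi)^2H\,d\pi\le CN^{-3/2}.$$
\end{lemma}

\begin{proof}
Let $\chi=1$ or $\chi=(v\cdot\xi)^2$. By \eqref{eq:ibp} with $\phi=x|x|^p\chi$, we have $\int|x|^p\chi H\,d\pi\le(p+1)\int|x|^p\chi\,d\mu$. This gives the first bound, and also $\int x^4d\mu\le Cm/N$. The second bound then follows by the Cauchy--Schwarz inequality.

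For the third it suffices to show that $\int(v\cdot\xi)^2d\pi\le CN^{-3/2}$. Since $\frac1{1-s}\ge1+s+\frac{s^2}2$, the identities \eqref{eq:m1} and \eqref{eq:lin} give $\frac12\int s^2\hat H\,d\pi(\eta)\le\frac H\beta+3m$. Integrating in $\xi$ and using $\hat H\ge\eps N/4$, we obtain $\iint s^2d\pi\,d\pi\le CN^{-3}$. The left side is the squared Hilbert--Schmidt norm of $\int\xi\otimes\xi\,d\pi$.
\end{proof}

\section{Convexity and spreading of the density}\label{sec:4}

\subsection{Convexity}

\begin{proposition}\label{prop:convex}
The function $V$ is a convex function of $\xi'$.
\end{proposition}

\begin{proof}
Fix a unit vector $v\perp e$. Put $\phi=\max\{-V_{vv},0\}$, $\psi=x_1\phi$ and $\sigma=V_{vv}+V_v^2+\phi\ge0$. We must show that $\psi=0$.

The generator of rotations in the plane of $x_1$ and $v$ acts on functions of $\xi'$ as $x_1\partial_v$, and it commutes with the kernel $\frac1{1-s}$. Applying it to the second equation in \eqref{eq:lin} gives
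$$\frac{x_1V_{vv}}\beta=\int\frac{y_1(\hat\sigma-\hat\phi)}{1-s}\,d\pi(\eta).$$
Integration by parts along the same rotation and \eqref{eq:m3} give $\int x_1^2(\sigma-\phi)\,d\pi=v^TMv-m\ge0$. Thus
\begin{equation}\label{eq:X}
\int x_1^2\sigma\,d\pi\ge X:=\int x_1^2\phi\,d\pi .
\end{equation}
Multiply the equation by $\psi$, integrate, and symmetrize in $y_1$. With $s''=s-x_1y_1$ we find
\begin{equation}\label{eq:Qpsi}
Q(\psi)=-\iint\frac{x_1^2\phi\;y_1^2\hat\sigma}{(1-s'')^2-x_1^2y_1^2}\,d\pi\,d\pi\le0 .
\end{equation}
The function $f=\psi/H$ is odd in $x_1$ and even in the other coordinates of $E$ and in $x_2,x_3$. Moreover $\int(H+2)f\xi\,d\pi$ points along the $x_1$-axis.

\emph{Case} (A). If $\psi\ne0$, then by \eqref{eq:gs} and \eqref{eq:Qpsi}, Proposition \ref{prop:A} applies to $f$ with $L=N+1$. By the Cauchy--Schwarz inequality and \eqref{eq:m2},
$$\Big(\int(H+2)fx_1\,d\pi\Big)^2\le m\int\frac{(H+2)^2}{H+3}f^2d\pi .$$
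Hence $m_L<m$, which is false.

\emph{Case} (B). Let $Y^2=\int\psi^2/H\,d\pi$ and $Z=|\int x_1^2\phi\,\xi'd\pi|$. By \eqref{eq:m2} and Lemma \ref{lem:mom},
$$X\le\sqrt m\,Y,\qquad Z\le CN^{-3/4}Y .$$
In \eqref{eq:Qpsi}, the reciprocal of the denominator is at least $1+2s''$. So for each $\eta$, the integral in $\xi$ of $x_1^2\phi$ divided by the denominator is at least $\max\{X-2Z,0\}$. Together with \eqref{eq:X} this gives
$$(1+b)^2Q(\psi)\le Q(\psi)\le-X^2+2XZ\le-X^2+CN^{-5/4}Y^2 .$$
On the other hand, Proposition \ref{prop:B} and $H\ge\eps N/4$ give
$$(1+b)^2Q(\psi)\ge\frac\eps{2N}Y^2-\Big(1+\frac CN\Big)X^2 .$$
Therefore $\frac\eps{2N}Y^2\le CN^{-5/4}Y^2$, and $Y=0$ for large $N$.
\end{proof}

\subsection{A lower bound for the spreading}
The next lemma says that $\mu$ fluctuates at least as much in any direction as in the direction $e$, even when the fluctuation is cut off at a multiple of $|y|$.

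\begin{lemma}\label{lem:spread}
In case {\rm(B)} there is $A=A(\eps)$ such that, for every $\xi$,
$$\int\min\Big\{\frac{(s'+b)^2}{1-s'},\,Ay^2\Big\}\hat H\,d\pi(\eta)\ge(1-\tau)(1-2x^2)\,m .$$
\end{lemma}

\begin{proof}
Let $\omega(p,y)=\min\{p^2,Ay^2\}$, and define $\kappa<1$ by
$$\int_0^\pi\omega(\cos\varphi,\sin\varphi)\,d\varphi=\kappa\int_0^\pi\sin^2\varphi\,d\varphi .$$
Fix $A\ge1$ so large that $\kappa\ge1-\frac\tau2$.

\emph{Step 1.} Let $v\perp e$ be a unit vector and $|t|\le5/N$. Write points of $\SN$ as $\eta=pv+ye+\eta''$. We claim that
\begin{equation}\label{eq:spread}
\int\omega(p-t,y)\,d\mu\ge\Big(\kappa-\frac CN\Big)m .
\end{equation}
Let $G\,dw$ be the pull-back of $\mu$ under the conformal map
$$T(\eta)=\frac{(p+t)v+\sqrt{1-t^2}\,(ye+\eta'')}{1+tp}.$$
Thus $G=(1-t^2)^{N/2}(1+tp)^{-N}g\circ T$. Composition with $T$ turns $p-t$ and $y$ into $p$ and $y$, each multiplied by a factor $1+O(1/N)$. So it suffices to prove that
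\begin{equation}\label{eq:spread2}
\int\big(\omega(p,y)-\kappa y^2\big)G\,dw\ge-\frac CN\int y^2G\,dw .
\end{equation}
The measure $dw$ is a multiple of $d\eta''\,d\varphi$, where $(p,y)=\varrho(\cos\varphi,\sin\varphi)$ and $\varrho^2=1-|\eta''|^2$. Since $G$ is even in $y$, we may work on one half circle. There $y=\sqrt{\varrho^2-p^2}$, the arc element is $dp/y$, and $G$ is a function of $p$.

Along this half circle, the projection of $T(\eta)$ onto $e^\perp$ is an affine function of $\frac p{1+tp}$. By Proposition \ref{prop:convex}, $G=(1+tp)^{-N}\exp\Phi\big(\frac p{1+tp}\big)$ with $\Phi$ convex. Writing $\zeta=\Phi'/(1+tp)$, we compute
$$(1+tp)^2\frac{G''}G\ge(\zeta-Nt)^2-2t\zeta+Nt^2=\big(\zeta-(N+1)t\big)^2-(N+1)t^2 .$$
Hence $G''\ge-\frac CNG$.

The function $(\omega-\kappa y^2)/y$ is even in $p$ and has integral zero. So it equals $\Theta''$ for an even function $\Theta$ with $\Theta(\varrho)=\Theta'(\varrho)=0$. On $(0,\varrho)$ the function $\Theta''$ is first negative and then positive, whence $\Theta'\le0$ and $\Theta\ge0$ there. Since $|\Theta''|\le Ay$ and $y$ decreases with $|p|$, we also have $\Theta\le Ay$. Thus
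$$\int_{-\varrho}^\varrho(\omega-\kappa y^2)G\,\frac{dp}y=\int_{-\varrho}^\varrho\Theta G''dp\ge-\frac{CA}N\int_{-\varrho}^\varrho y^2G\,\frac{dp}y .$$
This proves \eqref{eq:spread2}.

\emph{Step 2.} Write $\omega=\omega(p-t,y)$. We have $\partial_y(y\omega)\ge\omega$ and $|\partial_p(y\omega)|\le2\sqrt A\,y^2$. Hence $\nabla(y\omega)\cdot\nabla y\ge\omega-C|y|^3$ on $\SN$. By \eqref{eq:ibp}, \eqref{eq:spread} and Lemma \ref{lem:mom},
$$\int\omega\hat H\,d\pi\ge\big(\kappa-CN^{-1/2}\big)m .$$

We may assume that $x^2\le\frac12$. Take $v=\xi'/|\xi'|$ and $t=-b/|\xi'|$, so that $|s'+b|\ge|\xi'|\sqrt\omega$. We have $1-s'\le1+b+|s'+b|$, and $\ell\mapsto\frac{\ell^2}{1+b+\ell}$ increases for $\ell\ge0$. So the minimum in the statement is at least
$$\frac{|\xi'|^2\omega}{1+b+\sqrt\omega}\ge(1-x^2)\big((1-b)\omega-A^{3/2}|y|^3\big).$$
Integrating and using Lemma \ref{lem:mom} again completes the proof for large $N$.
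\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:sym} and \ref{prop:convex}, $u$ is a smooth convex function of $z\in E^\perp$. Since $u$ is not constant, $k\ge1$. Suppose, for a contradiction, that $k\ge\frac1\alpha-1$. Note that $\int(H+2)f\xi\,d\pi=\int(H+2)fz\,d\pi$ whenever $f$ depends only on $z$.

\emph{Case} (A). Let $L=\min\{2k+2,N+1\}$. Then $L\ge4$, $\alpha\ge\frac2L$ and $j=\frac L2-1\le k$. Add to each element of $\mathcal F$ the constant that makes $\int(H+\gamma)f\,d\pi=0$. This leaves $\E(f)$ unchanged and does not decrease $\int Hf^2d\pi$. By \eqref{eq:gs}, Proposition \ref{prop:A} applies to every non-zero element of the resulting $k$-dimensional space. Sum over a basis that is orthonormal for the weight $\frac{(H+2)^2}{H+3}$. Bessel's inequality and \eqref{eq:m2} give
$$km_L<\int(H+3)|z|^2d\pi=1-dm .$$
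But $km_L\ge km+1-Lm\ge km+1-(N+1)m=1-dm$, a contradiction.

\emph{Case} (B). Put
$$W=\big(b-4\tau m-m\min\{1,2x^2\}\big)H-\frac{C_1}N .$$
For large $N$ we have $W\ge\frac\eps{2N}H$. Let $F=(f_1,\dots,f_k)$ be a basis of $\mathcal F$ that is orthonormal in $L^2(Wd\pi)$. Then
\begin{equation}\label{eq:unit}
\int(F\cdot\zeta)^2H\,d\pi\le\frac{2N}\eps\qquad\text{for every unit vector }\zeta\in\R^k .
\end{equation}
Consider the symmetric kernel
$$S=\min\Big\{\frac{(s'+b)^2}{1-s'},\ A\max\{x^2,y^2\}\Big\}.$$
The function $s\mapsto\frac{(s+b)^2}{1-s}$ is convex. Averaging over the direction of $(y_1,y_2,y_3)$ therefore gives
$$\sum_i\D(f_i)\ge\iint S\,\big(|F|^2-F\cdot\hat F\big)H\hat H\,d\pi\,d\pi .$$
By symmetry, the integral of $S|F\cdot\hat F|H\hat H$ is at most twice its integral over $\{y^2\ge x^2\}$. On that set $S\le Ay^2$. Writing $\hat F=|\hat F|\zeta(\eta)$ with $|\zeta|=1$, we have there
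$$2S|F\cdot\hat F|\le\tau S|\hat F|^2+\frac A\tau y^2\big(F\cdot\zeta(\eta)\big)^2 .$$
By \eqref{eq:unit} and Lemma \ref{lem:mom}, the last term contributes at most $CNm$. Lemma \ref{lem:spread} now yields
$$\sum_i\D(f_i)\ge(1-\tau)^2m\int\big(1-\min\{1,2x^2\}\big)|F|^2H\,d\pi-CNm .$$
We sum Proposition \ref{prop:B} over $i$, using $Q(Hf_i)=0$, and then apply Bessel's inequality:
$$k-CNm=\int W|F|^2d\pi-CNm\le\sum_i\Big|\int(H+2)f_iz\,d\pi\Big|^2\le\int\frac{(H+2)^2}W|z|^2d\pi .$$
Since $W\ge\frac\eps{2N}H$,
$$\frac{b(H+2)^2}W\le H+\frac{H(bH-W)+8bH}W\le H+\frac{2N}\eps\big(4\tau+2x^2\big)mH+C .$$
Integrate this against $|z|^2d\pi$, and use \eqref{eq:m1}, \eqref{eq:m2}, Lemma \ref{lem:mom}, $Nm\le1$ and $8\tau/\eps=\eps/8$. We arrive at
\begin{equation}\label{eq:final}
kb+dm\le1+\frac\eps8Nm+Cm .
\end{equation}
Our assumption on $k$ means that $kb\ge1$. If $d\ge\eps N/4$, the left side of \eqref{eq:final} is thus at least $1+\frac\eps4Nm$. If $d<\eps N/4$, then $kb\ge(1-\frac\eps4)(1+\eps)\ge1+\frac\eps2Nm$. In both cases \eqref{eq:final} fails for large $N$.
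\end{proof}

Corollary \ref{cor} follows from (A), and from (B) with $\eps/2$ in place of $\eps$.

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:6}

We begin with a blow-up lemma of Brezis--Merle type \cite{BM}.

\begin{lemma}\label{lem:blow}
Let $u_i$ solve \eqref{eq:main} with parameters $\alpha_i\to\alpha>0$, and suppose that $\max g_i\to\infty$. Then, along a subsequence, $\mu_i\rightharpoonup\alpha\sum_{p\in\mathcal P}\delta_p$ for a set $\mathcal P$ of $1/\alpha$ points.
\end{lemma}

\begin{proof}
We may assume that $\mu_i\rightharpoonup\mu$. Let $\mathcal P=\{p:\mu(\{p\})\ge\alpha/2\}$. By \eqref{eq:green}, $g_i=e^{c_i+\beta_iT_i}$ with $T_i=\int\log\frac2{1-\xi\cdot\eta}\,d\mu_i(\eta)\ge0$, and hence $c_i\le0$.

A point outside $\mathcal P$ is the center of a ball $B$ with $\mu_i(B)\le\sigma<\alpha/2$ for large $i$. By Jensen's inequality, $e^{\beta_iT_i}$ is bounded in $L^q$ on a smaller ball, for some $q>1$. So $T_i$ is bounded near that point. As $\max g_i\to\infty$, it follows that $\mathcal P\ne\emptyset$.

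For $p\in\mathcal P$ we have $\liminf e^{\beta_iT_i}\ge(1-\xi\cdot p)^{-N/2}$ wherever $\xi\cdot p\ge0$, and this function is not integrable. Fatou's lemma forces $c_i\to-\infty$. Thus $\mu$ is supported in $\mathcal P$.

Fix $p\in\mathcal P$ and let $\sigma=\mu(\{p\})$. Apply \eqref{eq:chord} with $v=p$, and with $\varphi$ equal to $1$ near $1$ and to $0$ near $p\cdot p'$ for each $p'\in\mathcal P\setminus\{p\}$. The kernel in \eqref{eq:chord} is bounded, and it is continuous at every point of $\mathcal P\times\mathcal P$. In the limit we get $2\sigma(1-\sigma)=2(1-\alpha)\sigma$, that is, $\sigma=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We maximize at fixed energy, in the spirit of the microcanonical approach of \cite{CLMP}. Let $\mathcal G=\mathfrak S_{k+1}\times O(N+1-k)$, where $\mathfrak S_{k+1}$ acts on $\R^k$ as the symmetry group of a regular simplex with vertices on $\SN$. Let $\mathcal X$ be the space of $\mathcal G$-invariant functions in $H^{N/2}(\SN)$ with mean zero. On $\mathcal X$ put
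$$\|u\|^2=\frac1{(N-1)!}\int uP_Nu\,dw,\qquad\mathcal B(u)=\frac1N\log\int e^{Nu}dw .$$
The functional $\mathcal B$ is convex, vanishes at $0$, and is positive elsewhere. By Beckner's inequality and Rellich's theorem it is weakly continuous. So its maximum $\Phi(t)$ on the ball $\|u\|\le t$ is attained at some $u_t$ with $\|u_t\|=t$.

By Lagrange's rule and symmetry, $u_t$ solves \eqref{eq:main} with a parameter $\alpha_t$, and $\alpha_tt^2=\int g_tu_t\,dw>0$. Theorem \ref{thm:main} shows that $\alpha_t\le1$. The function $\Phi(t)=\sup_{\|u\|=1}\mathcal B(tu)$ is convex, and $\alpha_tt$ is a subgradient at $t$. Hence $\Phi(t)=\int_0^t\alpha_rr\,dr$.

Let $\chi_\delta$ be the uniform probability density on the $\delta$-neighborhood of the vertices. Let $\phi_\delta\in\mathcal X$ solve $P_N\phi_\delta=(N-1)!(\chi_\delta-1)$. The Green function behind \eqref{eq:green} gives
$$\|\phi_\delta\|^2=-\iint\log(1-\xi\cdot\eta)\chi_\delta(\xi)\chi_\delta(\eta)\,dw\,dw+O(1)\ge\frac2{k+1}\log\frac1\delta-O(1).$$
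By Jensen's inequality, $\mathcal B(u)\ge\int\chi_\delta u\,dw-\log\frac1\delta-O(1)$. Therefore $\Phi(t)\ge t\|\phi_\delta\|-\log\frac1\delta-O(1)$. Choosing $\log\frac1\delta=\frac{t^2}{2(k+1)}$, we find $\Phi(t)\ge\frac{t^2}{2(k+1)}-O(t)$.

So there are $t_i\to\infty$ with $\alpha_{t_i}\to\alpha\in[\frac1{k+1},1]$. The densities $g_{t_i}$ are unbounded, since otherwise \eqref{eq:green} would bound $u_{t_i}$, and hence $\alpha_{t_i}t_i^2$. By Lemma \ref{lem:blow}, a subsequence concentrates on a $\mathcal G$-invariant set $\mathcal P$ of $1/\alpha\le k+1$ points. As $N+1-k\ge2$, this set lies in $\R^k$. Every non-zero orbit of $\mathfrak S_{k+1}$ in $\R^k$ has at least $k+1$ points, with equality only for regular simplices. Thus $\alpha=\frac1{k+1}$ and $\mathcal P$ is a regular $k$-simplex.

Each $u_{t_i}$ is a function of $k$ coordinates. If infinitely many were functions of $k-1$ coordinates, then $\mathcal P$ would be invariant under a conjugate of $O(N+2-k)$. Being finite, it would lie in a subspace of dimension $k-1$, which is false.
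\end{proof}

\end{document}
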